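# The Alperin–McKay conjecture for every prime other than 3

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $B$ be an $\ell$-block of a finite group and $b$ its Brauer correspondent. The Alperin–McKay conjecture asserts that $B$ and $b$ have the same number of height zero characters. Späth [Sp13] reduced it to an inductive condition on the blocks of quasi-simple groups. Blocks satisfying that condition are called *AM-good*.

**Previous results.** Ruhstorfer [Ru25] proved the conjecture for $\ell=2$, so far the only prime for which it is known for all groups. For $\ell\ge5$ the inductive condition is known for:

- alternating groups and defining characteristic [Sp13];
- sporadic groups [Br], and Suzuki and Ree groups [Ma];
- blocks with cyclic defect groups [KS];
- type $A$ [Ru22b], and types $B$ and $C$ in odd characteristic [BR].

Type $D$ and the exceptional types remained open in general. The block-free McKay conjecture is a theorem of Cabanes and Späth [CS26]. The recent proof of the blockwise weight conjecture [OAI], together with [KM13], gives the numerical Alperin–McKay equality for abelian defect groups.

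**Theorem A.** *Let $\ell\ge5$. Every non-abelian finite simple group satisfies the inductive Alperin–McKay condition at $\ell$. Together with [Ru25], the Alperin–McKay conjecture therefore holds for all blocks of all finite groups at every prime other than 3.*

The prime 3 is not treated here. The new ingredient is the following.

**Theorem B.** *Let $\mathbf G$ be simple and simply connected, not of type $A$, in characteristic $p$. Let $F$ be a Frobenius map with $G=\mathbf G^F$ quasi-simple, and let $5\le\ell\ne p$. Then every quasi-isolated $\ell$-block of $G$ is AM-good.*

We follow the strategy of [CS13, Ma, BS, Ro]. Its main obstacle is to extend an $e$-cuspidal character to its inertia group, compatibly with automorphisms. We do this in Theorem 6.1. Cyclic block theory gives extensions over the rank one reflection subgroups, and the Zariski–van Kampen theorem glues them. The remaining obstruction is removed by descent from a character of the whole group. That step is inspired by the multiplicity one argument of Lusztig and Geck for the Howlett–Lehrer cocycle.

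The preprint [OAI] is used only for the single group ${}^2E_6(2)$ at $\ell=5$.

## 2. Four lemmas

Throughout, $\ell\ge5$. For an $\ell$-element $x$, let $d^x\theta$ be the function $y\mapsto\theta(xy)$ on the $\ell$-regular elements centralizing $x$. Put $\theta^\circ=d^1\theta$.

**Lemma 2.1.** *Let $W$ be a finite complex reflection group, and let $W_\Pi$ denote the pointwise stabilizer of a reflecting hyperplane $\Pi$. Let $W\trianglelefteq\hat W$, with $\hat W$ permuting the groups $W_\Pi$. Suppose a central extension of $\hat W$ by $\mathbb C^\times$ has a $\hat W$-equivariant family of splittings $\sigma_\Pi$ over the $W_\Pi$. Then it has an equivariant splitting over $W$, so it is inflated from $\hat W/W$.*

*Proof.* The braid group of $W$ is the fundamental group of the complement of a hypersurface in affine space. By Zariski–van Kampen it is generated by meridians $g_i$, subject only to relations $g_i=ug_ju^{-1}$ with $u$ a word in the generators. Each $g_i$ maps to a generator $r_i$ of some $W_{\Pi_i}$, and $W$ is obtained by adding the relations $g_i^{|W_{\Pi_i}|}=1$ [BMR].

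By equivariance the elements $\sigma_{\Pi_i}(r_i)$ satisfy all these relations. Every $\Pi$ is conjugate to some $\Pi_i$, so the resulting splitting extends every $\sigma_\Pi$. It is unique with this property, hence equivariant. ∎

**Lemma 2.2.** *Let $W\le GL_n(\mathbb C)$ be a finite reflection group with no irreducible factor $G(3,3,3)$. Every $\eta\in\mathrm{Irr}(W)$ extends to its stabilizer in $N_{GL_n(\mathbb C)}(W)$.*

*Proof.* If $W$ is irreducible, first extend $\eta$ to $W\mathbb C^\times$. This does not change its stabilizer. The finite group $N(W)/W\mathbb C^\times$ has cyclic Sylow subgroups [BMM99, §3], so there is no further obstruction. In general the stabilizer is a product of wreath products of such stabilizers and the general linear group of the fixed space, and we use tensor induction. ∎

**Lemma 2.3.** *Let $\langle x\rangle$ be a normal subgroup of order $\ell$ of a finite group $J$, and let $\theta$ be an $\ell$-rational character of $J$. Then $d^x\theta$ is the restriction of a virtual Brauer character of $J$.*

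*Proof.* Afford $\theta$ by a lattice $T$ over the Witt vectors of $\overline{\mathbb F}_\ell$. Put $T_0=T^{\langle x\rangle}$ and $T_1=T/T_0$. The $\ell-1$ non-trivial eigenspaces of $x$ are Galois conjugate. Each has the same Brauer character on $C_J(x)$ as the $J$-module $T_1/(x-1)T_1$. The non-trivial $\ell$-th roots of unity sum to $-1$, so $[T_0/\ell T_0]-[T_1/(x-1)T_1]$ is as required. ∎

**Lemma 2.4.** *Let $J/X$ be an $r$-group, where $r\ne\ell$ is prime. Let $\mathcal E\subseteq\mathrm{Irr}(X)$ be a $J$-stable basic set of $\ell$-rational characters for a union of blocks.*

*(a) Any extension to $J$ of a member of $\mathcal E$ is $\ell$-rational.*

*(b) Suppose $\theta\in\mathbb Z\mathcal E$ and $\theta^\circ$ is the restriction of a virtual Brauer character of $J$. Then $\theta$ is invariant. Every invariant member of $\mathcal E$ whose coefficient in $\theta$ is prime to $r$ extends to $J$.*

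*Proof.* The decomposition matrix of $\mathcal E$ and its inverse are $J$-invariant integer matrices. Non-trivial orbits have length divisible by $r$. Hence the submatrix $(d_{\chi\varphi})$ on invariant characters is invertible modulo $r$.

Identify $H^2(J/X,\mathbb C^\times)$ with $H^2(J/X,\overline{\mathbb F}_\ell^\times)$. By Clifford theory $d_{\chi\varphi}$ is the dimension of a projective representation of $J/X$. Its class is the quotient of the obstruction classes of $\chi$ and $\varphi$. So $r\mid d_{\chi\varphi}$ unless these classes agree, and the submatrix is block diagonal modulo $r$ according to obstruction classes.

(b) Invariance is clear. The coefficient in $\theta^\circ$ of an invariant, non-extendible $\varphi$ is divisible by $r$. Now invert the diagonal blocks belonging to non-trivial classes.

(a) Let $\hat\chi$ extend $\chi$, and choose an invariant $\varphi$ with $r\nmid d_{\chi\varphi}$. Then $\varphi$ has an extension $\hat\varphi$. The part of $\hat\chi^\circ$ above $\varphi$ is $\hat\varphi\xi$, with $\xi$ a character of $J/X$ of degree prime to $r$. A Galois automorphism fixing the $\ell'$-roots of unity fixes $\hat\chi^\circ$ and multiplies $\hat\chi$ by a linear character $\kappa$ of $J/X$. Thus $\kappa\xi=\xi$, and taking determinants gives $\kappa=1$. ∎

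## 3. Setting and quoted results

Let $G$ be as in Theorem B, defined over $\mathbb F_q$ with $q=p^f$, and let $e$ be the order of $q$ modulo $\ell$. Ordinary letters denote groups of $F$-fixed points, and $\mathbf T_e$ is the Sylow $e$-torus of a torus $\mathbf T$. Let $\mathbf G\le\tilde{\mathbf G}$ be the usual regular embedding, with equality if $Z(\mathbf G)=1$. Let $E$ be the group of field and graph automorphisms, acting on $\tilde G$.

Since $|\tilde G:GZ(\tilde G)|=|Z(G)|\le4$, we have $\tilde G=G^+\times Z(\tilde G)_\ell$ with $G^+/G$ an $\ell'$-group. We consider only characters trivial on $Z(\tilde G)_\ell$, and take defect groups in $G^+$.

### 3.1. Clifford theory

Let $A\le G$ be an $\ell$-subgroup with $\tilde G=G\,C_{\tilde G}(A)$, and put $N=N_{\tilde G}(A)$. Let $(H,E_H)$ be $(\tilde G,GE)$ or $(N,N_{GE}(A))$. Call $\theta_0\in\mathrm{Irr}(H\cap G)$ *good* if
$$(HE_H)_{\theta_0}=H_{\theta_0}(E_H)_{\theta_0}$$
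and $\theta_0$ extends to both factors. We use two results.

**(R1)** [CS19, Sp25] Every $\tilde G$-orbit in $\mathrm{Irr}(G)$ contains a good character.

**(R2)** [Ru22a, Theorem 2.1 and Lemma 2.2, which include $D_4$] Let $A\ne1$ be characteristic in a defect group of a block of $G$. Let $\chi_0\in\mathrm{Irr}(G)$ and $\psi_0\in\mathrm{Irr}(N_G(A))$ be good characters in this block and its Brauer correspondent. Suppose that:

- (a) they have the same stabilizer in $N_{\tilde GE}(A)$;
- (b) they lie under $\chi\in\mathrm{Irr}(\tilde G)$ and $\psi\in\mathrm{Irr}(N)$ with the same central character on $Z(\tilde G)$, and each element of $N_{GE}(A)_{\psi_0}$ multiplies $\chi$ and $\psi$ by a common character of $\tilde G/G$;
- (c) the Clifford correspondents of $\chi$ over $\chi_0$ and of $\psi$ over $\psi_0$ lie in blocks corresponding under block induction.

Then $(\chi_0,\psi_0)$ satisfies the character triple relation of the inductive condition.

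It is convenient to turn multiplication by linear characters into conjugation. Put $\Lambda=\mathrm{Irr}(G^+/G)$, and let $\mu$ be the group of $|\Lambda|$-th roots of unity. Define
$$K=G^+\times\mu,\qquad \hat K=K\rtimes(\Lambda\rtimes E),$$
where $\nu\in\Lambda$ acts by $(g,m)\mapsto(g,\nu(g)m)$. For $Z(\tilde G)\le H\le\tilde G$ put $K_H=(H\cap G^+)\times\mu$. We identify a character $\theta$ of $H$ with the character $\theta\times\mathrm{id}_\mu$ of $K_H$, and similarly for blocks.

**Lemma 3.1.** *Let $(H,\hat H)$ be $(\tilde G,\hat K)$ or $(N,N_{\hat K}(A))$. A character $\theta\in\mathrm{Irr}(H)$ extends to $\hat H_\theta$ if and only if it lies over a good character. For any extension, the $\Lambda_\theta$-fixed subspace affords a good character $\theta_0$ of $H\cap G$. The group $H_{\theta_0}$ is the common kernel of $\Lambda_\theta$.*

*Proof.* Put $J=K_H\Lambda$. The group $(H\cap G^+)/(H\cap G)$ permutes regularly the characters of $\mu\times\Lambda$ over $\mathrm{id}_\mu$. The stabilizer of $\mathrm{id}_\mu\times1$ in $\hat H$ is $\mu\times\Lambda E_H$. Hence
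$$\theta_0\longmapsto\Theta=\mathrm{Ind}^J(\theta_0\times\mathrm{id}_\mu\times1)$$
is a bijection from $\mathrm{Irr}(H\cap G)$ onto $\mathrm{Irr}(J\mid\mathrm{id}_\mu)$. The stabilizer of $\Theta$ is $J(E_H)_{\theta_0}$, and $\Theta$ extends to it exactly when $\theta_0$ extends to $(E_H)_{\theta_0}$.

The restriction of $\Theta$ to $K_H$ is induced from $\theta_0$. For $\theta$ above $\theta_0$, the stabilizer of the $H$-orbit of $\theta_0$ is $J\hat H_\theta$. Thus $\theta_0$ is good exactly when $\theta$ occurs once in $\Theta$ and $\Theta$ extends to $J\hat H_\theta$. The Clifford correspondence over $\theta$ gives the first two claims. The last holds for any multiplicity-free restriction with abelian quotient. ∎

By (R1), every irreducible character of $\tilde G$ therefore extends to its stabilizer in $\hat K$.

### 3.2. Blocks

**(R3)** For an $F$-stable Levi subgroup $\mathbf M$ of a connected reductive group $\mathbf H$ and an $\ell$-element $x\in M$,
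$$d^x\circ{}^*R_{\mathbf M}^{\mathbf H}={}^*R_{C^\circ_{\mathbf M}(x)}^{C^\circ_{\mathbf H}(x)}\circ d^x$$
[CE04, Theorem 21.4]. If $\ell$ is good for $\mathbf H$ and $Z(\mathbf H)$ is connected, then $\mathcal E(H,\ell')$ is a basic set [GH]. Its members are then $\ell$-rational, because the set is Galois stable.

Fix a block $B$ of $\tilde G$ in $\mathcal E_\ell(\tilde G,s)$, where $s$ is an $\ell'$-element with quasi-isolated image $\bar s\in\mathbf G^*$. By [KS] we may assume its defect groups are non-cyclic. Until §7.2 we exclude the principal 5-block of $E_8(q)$.

Put $\mathbf C=C_{\tilde{\mathbf G}^*}(s)$. To a unipotent $e$-cuspidal pair $(\mathbf L_s,\lambda_s)$ of $\mathbf C$ attach the Levi subgroup $\mathbf L\le\tilde{\mathbf G}$ dual to $C_{\tilde{\mathbf G}^*}(Z^\circ(\mathbf L_s)_e)$. Let $\lambda\in\mathcal E(L,s)$ be the Jordan correspondent of $\lambda_s$.

The next statement is from [CE94, CE99, KM15] for good primes, and from [En, KM13] for $E_8$ at 5. For the connected centre setting and the compatibility with Jordan decomposition, see also [KM24, Theorem 1 and §§2–3].

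**(R4)** For an $e$-split Levi subgroup $\mathbf H\ge\mathbf L$, the constituents of $R_{\mathbf L}^{\mathbf H}\lambda$ lie in one block $B_H$. This labels the blocks in $\mathcal E_\ell(H,s)$ bijectively by the $C_{H^*}(s)$-classes of pairs with $\lambda_s$ of central defect. Central defect is automatic if $\ell$ is good for $\mathbf L$. Lusztig induction maps
$$\mathcal X_H=\mathrm{Irr}(B_H)\cap\mathcal E(H,s)$$
into $\mathbb Z\,\mathrm{Irr}(B_{\tilde G})$.

Fix the pair labelling $B$. Then $\mathbf L=C^\circ_{\tilde{\mathbf G}}(Z(L)_\ell)$, $L=C_{\tilde G}(Z(L)_\ell)$ and $\mathrm{bl}(\lambda)^H=B_H$. Some Jordan decomposition maps $\mathcal X_H$ onto the $e$-Harish-Chandra series of $(\mathbf L_s,\lambda_s)$ in $C_{H^*}(s)$.

**(R5)** [BMM93; CS13, §3; Ro, §3] The Digne–Michel Jordan decomposition is compatible with automorphisms and with multiplication by linear characters. The group $W_H=N_H(\mathbf L,\lambda)/L$ is the relative Weyl group of the series in (R4). It is a reflection group with no factor $G(3,3,3)$. The series has an automorphism-equivariant labelling $\rho_\eta$, for $\eta\in\mathrm{Irr}(W_H)$. The multiplicity of $\rho_\eta$ in the Lusztig induction of $\lambda_s$ is $\pm\eta(1)$, and
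$$\rho_\eta(1)_\ell=\bigl(|C_{H^*}(s):L_s|\,\lambda_s(1)\,\eta(1)/|W_H|\bigr)_\ell .$$

Now put
$$A=Z(L)_\ell\cap G,\qquad V=\{x\in A:x^\ell=1\},\qquad N=N_{\tilde G}(A),$$
$$W=N_\lambda/L,\qquad \hat W=N_{\hat K}(A)_\lambda/K_L,\qquad \Omega=\hat W/W\le\Lambda\rtimes E .$$
Let $b$ be the unique block of $N$ covering $\mathrm{bl}(\lambda)$. We write $K_L.P$ for the preimage of $P\le\hat W$, and $K.Q$ for that of $Q\le\Omega$.

Choose dual $F$-stable maximal tori $\mathbf T\le\mathbf L$ and $\mathbf T^*\le\mathbf L_s$, the latter maximally split in $\mathbf L_s$. The cocharacter lattice $Y$ of $\mathbf T\cap\mathbf G$ is spanned by the root system $\Phi$ of $\mathbf G^*$. Let $\Phi_s$ and $W_s$ be the root system and Weyl group of $\mathbf C$, and write $F=qw_F$.

Let $\zeta\in\mathbb Z_\ell$ be the root of unity congruent to $q^{-1}$. Let $\mathcal V$ be the $\zeta$-eigenspace of $w_F$ in the part of $Y\otimes\mathbb Q_\ell$ orthogonal to the roots of $\mathbf L_s$. This is the reflection representation of $W$.

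**Lemma 3.2.**

*(a) The $\ell$-elements of $Z(\mathbf L_s)^F$ lie in $Z^\circ(\mathbf L_s)_e$. The character $\lambda$ has central defect, and $A$ and $V$ are reductions of a lattice in $\mathcal V$.*

*(b) If $\ell$ is good for $\mathbf G$, then $C_{\tilde{\mathbf G}}(V)=\mathbf L$.*

*(c) The blocks $b$ and $B$ have a common defect group $D$, with $D/A$ a Sylow $\ell$-subgroup of $W$. The subgroup $A$ is characteristic in $D$.*

*Proof.* (a) By [Bo], $\bar s$ has order at most 6. The element $w_F$ normalizes $\langle\bar s\rangle$, and $\mathrm{Aut}(\Phi)_{\bar s}/W_s$ is a $\{2,3\}$-group. Hence the $\ell$-part of $w_F$ lies in $W_s$. It acts trivially on every $e$-subtorus, so it lies in the Weyl group of $\mathbf L_s$. Thus the polynomial order of $Z^\circ(\mathbf L_s)$ has no cyclotomic factor of index $e\ell^i$ with $i>0$.

As $\mathbf L$ is proper, $\ell$ is good for it, so $\ell\nmid|Z(\mathbf L_s):Z^\circ(\mathbf L_s)|$. Since $\lambda_s$ has central defect, (a) follows.

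(b) The centralizer is a Levi subgroup $\mathbf M\ge\mathbf L$ whose centre is a torus containing $V$. By (a), $Z(\mathbf M)_e$ has the same rank as $Z(\mathbf L)_e$. Hence $\mathbf M=\mathbf L$.

(c) Clifford theory gives the stated shape for a defect group $D$ of $b$. An element of order $\ell$ in $W$ acts non-trivially on a $\mathbb Z_\ell$-lattice. So it has a Jordan block of size at least $\ell-1>2$ on $V$. Any abelian normal subgroup $A'$ of $D$ satisfies $[A,A',A']=1$, and therefore lies in $A$. Thus $A$ is characteristic and $N_{\tilde G}(D)\le N$. Brauer's first main theorem finishes the proof. ∎

Consequently $\dim\mathcal V\ge2$, and the stabilizer of $B$ in $\hat K$ is $K.\Omega$. The group $\Omega^0=C_{\hat W}(A)$ meets $W$ trivially, so it centralizes $W$. We also view it as a normal subgroup of $\Omega$.

## 4. Height zero characters

By (R4) and (R5) we may write $\mathcal X_H=\{\chi^H_\eta:\eta\in\mathrm{Irr}(W_H)\}$. This labelling is equivariant for the stabilizer of $\mathbf H$ in $\hat W$, for the following reasons.

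- If $C_{\mathbf H^*}(s)$ has only classical factors, the Jordan decomposition is unique.
- For unipotent characters of $G_2$ and $F_4$, apply (R5) to $\mathbf G$ itself.
- Otherwise $C_{\mathbf H^*}(s)$ has a factor $E_n$ and at most one further factor, of type $A_1$ or $A_2$. Automorphisms then fix all its unipotent characters [GM, §4.5], so every Jordan decomposition is equivariant.

Choosing labellings on orbit representatives makes the whole family $\hat W$-equivariant.

The characters of $\mathrm{bl}(\lambda)$ are the $\lambda\hat t$. Here $t$ runs over a group $\mathcal T$ of $\ell$-elements of $Z(\mathbf L^*)^F$, and $t\mapsto\hat t|_A$ is a bijection onto $\mathrm{Irr}(A)$.

For $t\in\mathcal T$ put $\mathbf C_t=C_{\mathbf C}(t)$. The component group of $Z(\mathbf C_t)$ has order prime to $\ell$. The only possible exception would be $\mathbf C_t$ of type $A_4^2$ in $E_8$, with $\ell=5$ and $s=1$. It does not occur, because $\mathbf L$ then contains $D_4$ for every non-principal block.

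By Lemma 3.2(a), $t\in Z^\circ(\mathbf C_t)_e$. Let $\mathbf H_t\ge\mathbf L$ be dual to the centralizer of this torus. Then $t$ is central in $\mathbf H_t^*$ and $C_{\mathbf H_t^*}(s)=\mathbf C_t$. The group $W_{H_t}$ is the stabilizer $W_t$ of $t$. Define the irreducible characters
$$\chi_{t,\eta}=\pm R_{\mathbf H_t}^{\tilde{\mathbf G}}\bigl(\hat t\,\chi_\eta^{H_t}\bigr),\qquad\eta\in\mathrm{Irr}(W_t).$$

**Proposition 4.1.** *This gives an $\Omega$-equivariant bijection onto $\mathrm{Irr}_0(B)$ from the $W$-orbits of pairs $(t,\eta)$ with $\ell\nmid|W:W_t|\,\eta(1)$.*

*Proof.* The function $\chi_{t,\eta}^\circ$ is unchanged if $\hat t$ is omitted, so $\chi_{t,\eta}\in\mathrm{Irr}(B)$ by (R4). By (R5) its height is the $\ell$-adic valuation of $|W:W_t|\,\eta(1)$. Equivariance is clear.

If two pairs give the same character, an element of $\mathbf C^F$ conjugates the data $(t,\mathbf H_t,\chi_\eta^{H_t})$ of one to those of the other. By uniqueness of the label of $B_{H_t}$, we may take it to normalize $(\mathbf L_s,\lambda_s)$. This proves injectivity.

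Let $\chi\in\mathrm{Irr}_0(B)$, and let $m$ be the multiplicity of $\lambda^\circ$ in $(\chi|_L)^\circ$. The idempotent $\epsilon$ of $b$ is a relative trace from a defect group, whose normalizer lies in $N$. Hence $\epsilon$ and $\mathrm{Tr}_N^{\tilde G}(\epsilon)$ have the same Brauer image at that defect group. So
$$\omega_\chi\bigl(\mathrm{Tr}_N^{\tilde G}(\epsilon)\bigr)=|\tilde G:N_\lambda|\,m\,\lambda(1)/\chi(1)$$
is an $\ell$-adic unit. As $\chi$ has height zero, $\ell\nmid m$.

Let $(\mathcal O,\mathfrak m)$ be a sufficiently large $\ell$-adic valuation ring. We claim that for every $F$-stable connected reductive $\mathbf H$ between $\mathbf L$ and $\tilde{\mathbf G}$, and every $\theta\in\mathcal O\,\mathrm{Irr}(H)$,
$$({}^*R_{\mathbf L}^{\mathbf H}\theta)^\circ\equiv(\theta|_L)^\circ\pmod{\mathfrak m\,\mathrm{IBr}(L)}.$$
If $\mathbf H\ne\mathbf L$, choose $x\in A$ with $\mathbf M=C^\circ_{\mathbf H}(x)\ne\mathbf H$. Write $d^x\theta=\xi^\circ$ with $\xi\in\mathcal O\,\mathrm{Irr}(M)$. By (R3),
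$$d^x({}^*R_{\mathbf L}^{\mathbf H}\theta)=({}^*R_{\mathbf L}^{\mathbf M}\xi)^\circ,\qquad d^x(\theta|_L)=(\xi|_L)^\circ .$$
Since $x$ is central in $L$, we have $d^x\equiv d^1$ on $\mathcal O\,\mathrm{Irr}(L)$. The claim follows by induction.

Thus ${}^*R_{\mathbf L}^{\tilde{\mathbf G}}\chi$ involves some $\lambda\hat t$, and $\chi\in\mathcal E(\tilde G,st)$. If $t=1$ we are done. Otherwise $\chi=\pm R_{\mathbf H_t}^{\tilde{\mathbf G}}(\hat t\chi')$ with $\chi'\in\mathcal E(H_t,s)$. By the first sentence of this proof, the pair labelling the block of $\chi'$ also labels $B$. After conjugating by $\mathbf C^F$ it is $(\mathbf L_s,\lambda_s)$, and $\chi$ has the required form. ∎

## 5. The group $\Omega$

The group $\Omega\cap\Lambda$ fixes the central character of $B$, so its order divides $|Z(G)|$. Hence the Sylow $r$-subgroups of $\Omega$ are cyclic for $r\ge5$, and for all $r$ if $q=2$.

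**In this section $\Omega$ is non-cyclic.** Then $\mathbf G$ is classical or of type $E_6$ or $E_7$, and $E$ contains no exceptional isogeny. By [Bo] the order of $\bar s$ divides 4 or 6. So one of the scalars $\phi=\pm p$ on $Y$ fixes $\bar s$. The scalars $p$ and $-1$, and hence $w_F$, fix every unipotent character of $L_s$ [GM, §4.5].

Let $\mathcal N$ be the group of elements of $\mathrm{Aut}(\Phi)$ which commute with $w_F$, fix $\bar s$ and stabilize $(\mathbf L_s,\lambda_s)$. Any element of $\hat W$ can be adjusted by $L$ so as to stabilize $(\mathbf T,\hat s)$. Its $\Lambda$-component is then determined by its action on $\mathbf T$. Lang's theorem and (R5) therefore give
$$\hat W=(\mathcal N\times\langle\phi\rangle)/\langle F\rangle W(\mathbf L_s)^F,\qquad \Omega=(\Gamma\times\langle\phi\rangle)/\langle f_0\phi^f\rangle .$$
Here $W(\mathbf L_s)$ is the Weyl group of $\mathbf L_s$, the group $\Gamma$ is the image of $\mathcal N$ in $\mathrm{Aut}(\Phi)_{\bar s}/W_s$, and $f_0\in Z(\Gamma)$ is the image of $\pm w_F$. In particular $\Gamma$ embeds in $\Omega$, and $\phi$ is central.

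**Lemma 5.1.** *A Sylow subgroup of $\Gamma$ is elementary abelian, or is a dihedral group $\langle\tau_1,\tau_2\rangle\rtimes\langle\gamma\rangle$ of order 8, with $\gamma$ exchanging $\tau_1$ and $\tau_2$. In the second case, if $z=\tau_1\tau_2$ lies in $\Omega^0$, then so do $\tau_1$ and $\tau_2$.*

*Proof.* The group $\mathrm{Aut}(\Phi)_{\bar s}/W_s$ is an extension of a group of diagram automorphisms by the component group of $C_{\mathbf G^*}(\bar s)$. So only the prime 2 in type $D_n$ needs discussion.

Choose coordinates in which a Sylow 2-subgroup $\Gamma_2$ comes from $W(B_n)$. By [Bo], $\bar s=\pm(1^a,(-1)^b,i^c)$, where $i^2=-1$ and $a=b$ if $c>0$. Its stabilizer in $W(B_n)$, modulo $W_s$, is elementary abelian unless $a=b>0$. In that case it is the stated dihedral group. The elements $\tau_1,\tau_2$ are sign changes in the first two blocks of coordinates, and $\gamma$ exchanges these blocks and negates the third.

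Suppose $\Gamma_2$ contains the cyclic subgroup of order 4. That subgroup is self-centralizing in $\mathrm{Aut}(\Phi)_{\bar s}/W_s$, which is $D_8$ or $S_4$. So it contains $f_0$. If $f_0$ had order 4, then $\Omega$ would be cyclic. Hence $f_0\in\langle z\rangle$, and $w_F$ preserves the three blocks of coordinates.

The roots of $\mathbf L_s$, the character $\lambda_s$ and the space $\mathcal V$ decompose accordingly. If $n_1n_2n_3\in\mathcal N$ lifts $z$, its components $n_1$ and $n_2$ therefore lie in $\mathcal N$ and lift $\tau_1$ and $\tau_2$. They act trivially on $\mathcal V$ if $n_1n_2n_3$ does. ∎

**Lemma 5.2.** *Let $r\in\{2,3\}$ divide $\ell-1$, and let $\Delta\le\Gamma$ be an elementary abelian $r$-group. The Sylow $r$-subgroup of $\Delta\langle\phi\rangle\le\Omega$ is the image of an $r$-subgroup $P\le\hat W$ acting diagonalizably on $V$.*

*Proof.* It suffices to lift the elements of $\Delta$ to $\mathcal N$ so that they generate on $\mathcal V$ an abelian group of exponent dividing $\ell-1$. We then adjoin the scalar $\phi$ and take a Sylow subgroup.

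Write $\mathcal V=\mathcal V_0\oplus\bigoplus_j\mathcal V_j$ and $W=\prod_jW_j$. Here $\mathcal V_0$ is fixed by $W_s$, and $j$ runs over the $F$-orbits $\Psi^k$ of irreducible components of $\Phi_s$. On $\mathcal V_0$ the group $\Delta$ itself acts.

Fix $j$, with stabilizer $\Delta_j$. The centralizer of $w_F$ in $\mathrm{Out}(\Psi^k)$ is generated by $w_F$ and by elements preserving each copy of $\Psi$. The latter are determined by their action on one copy. Unless $\Psi=D_m$ with $m\ge4$ even, this centralizer is thus generated by $w_F$ and $-1$. Both preserve $(\mathbf L_s,\lambda_s)$, so every element of $\Delta_j$ has a lift acting on $\mathcal V_j$ as a scalar $\pm\zeta^i$.

In the remaining case $\mathrm{Out}(\Psi)\le S_3$. So at most one further generator $\delta$ is needed, of order $r$ and preserving each copy.

- If $r=3$, choose a lift of 3-power order. It has order 3 on $\Psi^k$, since $\mathrm{Aut}(D_4)=W(F_4)$ has no element of order 9.
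- If $r=2$, the lifts come from $W(B_m)$. By the description of the classical relative Weyl groups [BMM93, §3], they act on $\mathcal V_j$ through $G(2d,1,a)$, and $W_j\ge G(2d,2,a)$. Here $2d=\mathrm{lcm}(2,e/\gcd(e,k))$ divides $\ell-1$. So some lift is a diagonal matrix of order dividing $\ell-1$.

In all cases an abelian group $\mathcal D_j\le GL(\mathcal V_j)$ of exponent dividing $\ell-1$ contains a lift of every element of $\Delta_j$.

Write $\Delta=\Delta_j\times\Delta'$. Lifts of the elements of $\Delta'$ identify the sum of the spaces in the orbit of $\mathcal V_j$ with $\mathcal V_j\otimes\mathbb Q_\ell[\Delta']$. The group $\Delta$ is abelian, and lifts may be altered independently by each factor of $W$. So every element of $\Delta$ has a lift acting on this sum through $\mathcal D_j\times\Delta'$. Do this for every orbit. ∎

**Lemma 5.3.** *If $q>2$, some $\Omega$-invariant $\chi\in\mathcal E(\tilde G,s)$ occurs in $R_{\mathbf L}^{\tilde{\mathbf G}}\lambda$ with multiplicity $\pm1$.*

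*Proof.* It suffices to find a Jordan decomposition mapping $R_{\mathbf L}^{\tilde{\mathbf G}}\lambda$ to $\pm R_{\mathbf L_s}^{\mathbf C}\lambda_s$. It is equivariant by §4, and we take the character labelled by $\eta=1$.

For classical groups use [GM, Theorem 4.7.2]. If $\mathbf C$ has only factors of type $A$, then $\lambda$ is uniform and any Jordan decomposition works.

In type $E_7$ the centralizer of $\bar s$ is disconnected, as $\Omega$ is non-cyclic. By [Bo] the remaining types of $\mathbf C$ are therefore $E_6$ and $D_4$ in $E_6$, and $E_6$ and $D_4A_1^2$ in $E_7$. The first three are Levi subgroups, and the last lies in a Levi subgroup of type $D_6$. Transitivity of Lusztig induction reduces these cases to the unipotent and the classical case. ∎

## 6. The extension theorem

**Theorem 6.1.** *The character $\lambda$ extends to $N_{\hat K}(A)_\lambda$.*

Let $\alpha\in H^2(\hat W,\mathbb C^\times)$ be the obstruction. Splittings of the corresponding central extension over $P\le\hat W$ are the same as extensions of $\lambda$ to $K_L.P$.

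**Lemma 6.2.** *The class $\alpha$ is inflated from a class $\bar\alpha\in H^2(\Omega,\mathbb C^\times)$.*

*Proof.* The group $\hat W$ acts on $\mathcal V$ up to scalars, so it permutes the reflecting hyperplanes of $W$. Such a hyperplane $\Pi$ determines an $e$-subtorus of $Z(\mathbf L)_e$ of corank one. Let $\mathbf M$ be its centralizer. It is proper because $\dim\mathcal V\ge2$, so $\ell$ is good for it.

The group $W_M=W_\Pi$ is cyclic of order dividing $\ell-1$. Hence $B_M$ has defect group $A$, which is cyclic modulo $A\cap Z(M)$. Apply cyclic block theory to the quotient by $A\cap Z(M)$. It gives an automorphism-equivariant bijection from $\mathrm{IBr}(B_M)$ to the irreducible Brauer characters of the Brauer correspondent, obtained from the heads of Green correspondents (see [KS]). The latter characters correspond to the extensions of $\lambda$ to $K_L.W_\Pi$.

Let $c\in\hat W$ stabilize $\Pi$. It fixes $\chi_1^M$. By (R3) the permutation modules $\mathbb Q\mathcal X_M$ and $\mathbb Q\,\mathrm{IBr}(B_M)$ are isomorphic. So $c$ fixes an irreducible Brauer character, and hence an extension of $\lambda$. Since $c$ centralizes $W_\Pi$, it fixes all these extensions.

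Choose one extension for a representative of each $\hat W$-orbit of hyperplanes, and transport it along the orbit. Lemma 2.1 applies. ∎

**Lemma 6.3.** *Let $U\le\Omega^0$ be an abelian $\ell'$-group such that $\lambda$ extends to $K_L.U$. Block induction gives bijections from the extensions of $\lambda$ to the blocks of $N_{K.U}(A)$ covering $b$, and from these to the blocks of $K.U$ covering $B$. In particular $\mathrm{Irr}(U)$ acts regularly on each of these sets.*

*Proof.* We have $C_{K.U}(A)=K_L.U$. The extensions are the canonical characters of the blocks of this group covering $\mathrm{bl}(\lambda)$. They are $W$-invariant, by Lemma 6.2 and because $U$ centralizes $W$. So no two of them are conjugate in $N_{K.U}(A)$, which gives the first bijection. The second is the Harris–Knörr correspondence, by Lemma 3.2(c). ∎

**Lemma 6.4.** *Assume $\Omega$ is non-cyclic and $q>2$. Let $r\ne\ell$, and let $P\le\hat W$ be an $r$-subgroup acting diagonalizably on $V$. Then $\lambda$ extends to $K_L.P$.*

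*Proof.* Here $\ell$ is good, and Lusztig restriction is independent of the parabolic subgroup [BM]. Let $x_1,\dots,x_n$ be an eigenbasis of $V$, and put $\mathbf M_i=C_{\tilde{\mathbf G}}(x_1,\dots,x_i)$. These are $P$-stable Levi subgroups, with $\mathbf M_0=\tilde{\mathbf G}$ and $\mathbf M_n=\mathbf L$. Put $J_i=K_{M_i}\cdot(K_L.P)$.

We construct $\chi_i\in\mathcal E(M_i,\ell')$ which extends to $J_i$ and satisfies
$$r\nmid\langle{}^*R_{\mathbf L}^{\mathbf M_i}\chi_i,\lambda\rangle .$$
For $i=0$ use Lemma 5.3 and (R1).

Given $\chi_i$, put $\theta={}^*R_{\mathbf M_{i+1}}^{\mathbf M_i}\chi_i$. Its constituents lie in $\mathcal E(M_{i+1},\ell')$, so they are trivial on the central element $x_{i+1}$. By (R3), $\theta^\circ=d^{x_{i+1}}\chi_i$.

An extension of $\chi_i$ to $J_i$ is $\ell$-rational by Lemma 2.4(a). Apply Lemma 2.3 to its restriction to $J_{i+1}$. This shows that $\theta^\circ$ is the restriction of a virtual Brauer character of $J_{i+1}$. Now
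$$\sum_{\xi}\langle\theta,\xi\rangle\,\langle{}^*R_{\mathbf L}^{\mathbf M_{i+1}}\xi,\lambda\rangle=\langle{}^*R_{\mathbf L}^{\mathbf M_i}\chi_i,\lambda\rangle$$
is prime to $r$, and its terms are constant on $P$-orbits. So for some invariant $\xi$ both factors are prime to $r$. By Lemma 2.4(b) this $\xi$ extends, and we put $\chi_{i+1}=\xi$.

Finally $\chi_n=\lambda$. ∎

*Proof of Theorem 6.1.* We show that $\bar\alpha$ is trivial on each Sylow $r$-subgroup $Q$ of $\Omega$. We may assume $Q$ is non-cyclic. Then $q>2$, $r\le3$, and $Q=\Gamma_r\langle\phi\rangle_r$ for a Sylow $r$-subgroup $\Gamma_r$ of $\Gamma$.

*Case 1: $r\mid\ell-1$.* Take $\Delta$ and $P$ as in Lemma 5.2. By Lemma 6.4 the central extension splits over $P$. Since $[P,P]$ is trivial on $V$ and $W$ is faithful on $V$, we have $[P,P]\cap W=1$. So every linear character of $P\cap W$ extends to $P$. We can therefore adjust the splitting to agree on $P\cap W$ with that of Lemma 6.2. It then descends, and $\bar\alpha$ is trivial on $\Delta\langle\phi\rangle_r$.

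This suffices unless $\Gamma_2$ is dihedral. In that case apply it to both Klein four-subgroups. In the central extension of $Q$, the preimage of $\langle z\rangle\langle\phi\rangle_2$ is then central. So the derived subgroup of the extension is generated by the commutator of lifts of $\tau_1$ and $\gamma$. This commutator has order 2 and maps to $z\ne1$. Thus the derived subgroup meets $\mathbb C^\times$ trivially, and the extension splits.

*Case 2: $r=3\nmid\ell-1$.* The 3-part $U$ of $\langle\phi\rangle$ acts trivially on $A$. The invariant character $\chi_1^{\tilde G}$ extends to $K.\Omega$, so some block of $K.U$ covering $B$ is $\Omega$-stable. By Lemma 6.3, some extension of $\lambda$ to $K_L.U$ is $\hat W$-stable. Hence the preimage of $U$ is central in the central extension of $Q$. As $Q/U$ is cyclic, this extension is abelian and splits. ∎

## 7. Proof of Theorem B

### 7.1. The general case

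**The bijection for $\tilde G$.** Fix an extension $\hat\lambda$ as in Theorem 6.1. For $t\in\mathcal T$ and $\eta\in\mathrm{Irr}(W_t)$ put
$$\psi_{t,\eta}=\mathrm{Ind}_{K_L.W_t}^{K_N}(\hat\lambda\,\hat t\,\eta),$$
where $\hat t$ is restricted from $H_t$. By Clifford theory this parametrizes $\mathrm{Irr}_0(b)$ equivariantly by the same orbits as in Proposition 4.1. So $\chi=\chi_{t,\eta}\mapsto\psi=\psi_{t,\eta}$ is an $\Omega$-equivariant bijection $\mathrm{Irr}_0(B)\to\mathrm{Irr}_0(b)$.

**Extensions.** All three factors of $\hat\lambda\hat t\eta$ extend to $K_L.\hat W_{t,\eta}$:

- For $\hat\lambda$ this is Theorem 6.1.
- The character $\hat t$ is linear of $\ell$-power order, and $\Omega$ has cyclic Sylow $\ell$-subgroups.
- For $\eta$ there is nothing to prove if $\Omega$ is cyclic. Otherwise let $\mathcal N$ act naturally on $\mathcal V\otimes\mathbb C$, and let $\phi$ act by a scalar chosen so that $F$ acts trivially. This is a representation of $\hat W$ extending that of $W$, and Lemma 2.2 applies.

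By induction of characters, $\psi$ has an extension $\hat\psi$ to its stabilizer in $N_{\hat K}(A)$. By (R1), $\chi$ has an extension $\hat\chi$ to $K.\Omega_\chi$.

**Matching the extensions.** The group $\Omega^0$ fixes every pair $(t,\eta)$, so $\Omega^0\le\Omega_\chi$. For an abelian $\ell'$-subgroup $U\le\Omega^0$, Lemma 6.3 gives a unique $\kappa_U\in\mathrm{Irr}(U)$ with
$$\mathrm{bl}(\hat\chi|_{K.U})=\mathrm{bl}\bigl(\kappa_U\,\hat\psi|_{N_{K.U}(A)}\bigr)^{K.U}.$$
By uniqueness, the $\kappa_U$ are compatible with restriction to subgroups and with conjugation by $\Omega_\chi$.

Let $\kappa$ be this character for $U=\Lambda_\lambda$, which is a normal subgroup of $\Omega$ of order at most 4. We claim that $\kappa$ extends to $\Omega_\chi$. It is invariant, so it suffices to extend it to a Sylow subgroup $Q$ of $\Omega_\chi$ containing $\Lambda_\lambda$.

This is automatic unless $[Q,Q]\cap\Lambda_\lambda\ne1$. In that case Lemma 5.1 gives $[Q,Q]=\langle z\rangle\le\Lambda_\lambda$ and $U'=\langle\tau_1,\tau_2\rangle\le\Omega^0$. As $Q$ is non-abelian, it exchanges $\tau_1$ and $\tau_2$. Hence $\kappa(z)=\kappa_{U'}(\tau_1)\kappa_{U'}(\tau_2)=1$, which proves the claim.

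Multiplying $\hat\psi$ by an extension of $\kappa$, we may assume $\kappa=1$. Let $\chi_0$ and $\psi_0$ be the good characters attached to $\hat\chi$ and $\hat\psi$ by Lemma 3.1. Conditions (a) and (b) of (R2) follow from $\Omega_\chi=\Omega_\psi$ and $b^{\tilde G}=B$.

**Blocks.** The restriction $\lambda|_{L\cap G}$ has norm $|\Lambda_\lambda|$. The group $\Lambda_\lambda$ has that many non-zero eigenspaces in $\hat\lambda$, permuted transitively by $L$. So these eigenspaces afford the distinct irreducible constituents $\lambda_j$ of the restriction. The blocks of $G$ covered by $B$ are the $\mathrm{bl}(\lambda_j)^G$.

These blocks are pairwise distinct. Indeed, equality of two of them gives $\lambda_j^n=\lambda_k$ for some $n\in N_G(A)$, by Lemma 3.2(c). Then $n\nu$ fixes $\lambda$ for some $\nu\in\Lambda$. This element commutes with $\Lambda_\lambda$, so it preserves each eigenspace. Hence $j=k$.

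Since $\kappa=1$, one block of $K\Lambda_\lambda$ covers both
$$\mathrm{bl}(\chi_0)\times\mathrm{id}_\mu\times1\quad\text{and}\quad\mathrm{bl}(\psi_0)^G\times\mathrm{id}_\mu\times1,$$
which are blocks of the normal subgroup $G\times\mu\times\Lambda_\lambda$. So these two blocks are conjugate by an element of $L$ in the common kernel of $\Lambda_\lambda$. Such an element fixes every $\lambda_j$. Therefore $\mathrm{bl}(\chi_0)=\mathrm{bl}(\psi_0)^G$.

Now let $I=\tilde G_{\chi_0}$, the common kernel of $\Lambda_\chi\ge\Lambda_\lambda$. The same eigenspaces afford the constituents of $\lambda|_{L\cap I}$, and these induce the blocks of $I$ covered by $B$. By the distinctness just proved, only one of those blocks covers $\mathrm{bl}(\chi_0)$. The block of the Clifford correspondent of $\chi$ is such a block, and so is the block induced from that of $\psi$. They are therefore equal, which is (c).

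Choose one pair $(\chi_0,\psi_0)$ for each $\Omega$-orbit in $\mathrm{Irr}_0(B)$, and extend $N_{\tilde GE}(A)$-equivariantly. This is well defined by (a). Restriction from $G^+$ to $G$ preserves heights. So we obtain an equivariant, block-preserving bijection of height zero characters, and by (R2) every block of $G$ covered by $B$ is AM-good.

### 7.2. The principal 5-block of $E_8(q)$

We use a standard fact [Sp13, CS15]. Let $X$ be quasi-simple with $\ell\nmid|Z(X)|$, and let $B$ be a block with $\mathrm{Out}(X)_B$ cyclic. Then any equivariant bijection of height zero characters makes $B$ AM-good.

Suppose moreover that $B$ has as defect group a Sylow subgroup $D$ with $C_X(D)=Z(D)Z(X)$. Then blocks of maximal defect are determined by their central characters on $Z(X)$. So the McKay bijection of [CS26], which is equivariant and preserves central characters, shows that $B$ is AM-good.

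For $E_8(q)$ and $\ell=5$ we have $e\in\{1,2,4\}$. A Sylow $e$-torus $\mathbf T$ is a maximal torus, and we may take $T_5\le D\le N_G(\mathbf T)$, with $C_G(T_5)=T$. The group $D$ contains an element acting on $\mathbf T$ with characteristic polynomial $(x^4+x^3+x^2+x+1)^2$. Its fixed points in $\mathbf T$ form a 5-group, so $C_G(D)=Z(D)$. As $\mathrm{Out}(G)$ is cyclic, the principal block is AM-good. This completes the proof of Theorem B. ∎

## 8. Proof of Theorem A

Let $S$ be a smallest simple group failing the inductive condition at $\ell$. By the results listed in §1, $S=G/Z(G)$ with $G$ as in Theorem B.

The quasi-isolated blocks of $G$, and of the quasi-simple components of its Levi subgroups, are AM-good by Theorem B and [Ru22b]. By minimality they are AM-good relative to the normalizers of their defect groups [Ru25, §14]. If $S$ has non-exceptional Schur multiplier, Ruhstorfer's reduction [Ru22a, Theorem C] now states that every block of $G$ is AM-good. Its assumption in type $D$ is (R1).

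So the multiplier is exceptional. By [KS] a Sylow $\ell$-subgroup $D$ is non-cyclic. This leaves $\mathrm O_8^+(2)$ and $G_2(4)$ at $\ell=5$, and $F_4(2)$ and ${}^2E_6(2)$ at $\ell=5,7$. In each case $|D|=\ell^2$, and $C_S(D)$ is the image of a maximal torus. We have $C_S(D)=D$, except for ${}^2E_6(2)$ at 5, where $C_S(D)=D\times C_3$.

Let $B$ be a block of maximal defect of the universal covering group $X$. All other blocks have cyclic defect groups.

If $\mathrm{Out}(X)_B$ is non-cyclic, it is $S_3$, and $B$ has $Z(X)$ in its kernel. Then $B$ is principal, or is the 5-block of ${}^2E_6(2)$ whose semisimple label has centralizer of type $D_4.3$. Both are quasi-isolated, so Theorem B applies.

If $\mathrm{Out}(X)_B$ is cyclic and $C_S(D)=D$, then §7.2 applies.

There remain the 5-blocks of the cover of ${}^2E_6(2)$ with $|\mathrm{Out}(X)_B|\le3$. The weight conjecture [OAI] implies, by Knörr–Robinson, that a block with abelian defect groups has as many characters as its Brauer correspondent. All these characters have height zero [KM13]. Apply this to $X$ and to a cyclic extension inducing $\mathrm{Out}(X)_B$. By Clifford theory, $B$ and its correspondent have equally many characters and equally many invariant ones. Hence there is an equivariant bijection, and $B$ is AM-good.

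So no such $S$ exists, and [Sp13, Theorem C] gives Theorem A. ∎
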